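\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corI}{Corollary}

\title{Stable compactifications of $\C^d$}
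\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that all high iterates of a polynomial mapping of $\C^d$ are algebraically stable on a single compactification with quotient singularities, provided that its dynamical degrees satisfy $\la_3<\la_1$ and, when $d=3$, $\la_2\ne\la_1^2$. This covers every automorphism of $\C^3$ with exponential degree growth, or its inverse. For compactifications dominating $\P^d$, the bound on $\la_3/\la_1$ cannot be raised uniformly in $d$.
\end{abstract}

\maketitle

\section*{Introduction}

A rational selfmap of a projective variety is \emph{algebraically stable} if its action on divisor classes commutes with iteration~\cite{FS}. Stability turns the computation of degrees into linear algebra, and is the usual starting point for constructing invariant currents. Birational surface maps have stable models by a theorem of Diller and Favre~\cite{DiF}, but general rational maps do not, see for instance~\cite{BDJ}. Favre and Jonsson~\cite[Theorem~A]{FJ2} proved that every polynomial mapping of $\C^2$ has an iterate that is stable on a compactification with quotient singularities.

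For polynomial mappings in dimension $d\ge3$, stable models have been found in explicit classes, such as monomial maps~\cite{JW} and quadratic automorphisms of $\C^3$~\cite{CG,Pr}. Here we give an existence theorem whose hypotheses involve only the dynamical degrees $\la_1,\dots,\la_d$ of the map. By a \emph{compactification} we always mean a normal projective variety with a morphism to $\P^d$ that is an isomorphism over $\C^d$.

\begin{thmA}
Let $F:\C^d\to\C^d$, $d\ge3$, be a dominant polynomial mapping with $\la_3<\la_1$. If $d=3$, assume also that $\la_2\ne\la_1^2$. Then there are a compactification $X$ with at worst abelian quotient singularities and an integer $n_0$ such that
\begin{equation*}
F^{(n+j)*}=F^{n*}F^{j*}\quad\text{on $\Pic(X)\otimes\Q$, for all $n,j\ge n_0$.}
\end{equation*}
In particular, $F^n$ is algebraically stable on $X$ for every $n\ge n_0$.
\end{thmA}

We prove more precisely that high iterates send all the divisors at infinity into one smooth curve or one point, along which $X$ is smooth. When $\la_2<\la_1$ they are all contracted to a superattracting point. The map need not be proper.

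With the convention that $\la_3=0$ on a surface, every plane map satisfies $\la_3<\la_1$, so this hypothesis is invisible in~\cite{FJ2}. In dimensions three and four it holds for large classes of automorphisms.

\begin{corI}
Let $F$ be a polynomial automorphism of $\C^3$ with $\la_1>1$. The conclusion of Theorem~A holds for $F$ unless $\la_1(F^{-1})=\la_1(F)^2$, and in that case it holds for $F^{-1}$. It also holds for every polynomial automorphism of $\C^4$ with $\la_1(F)>\la_1(F^{-1})$.
\end{corI}

The condition on $\la_3$ can be traded for an arithmetic one.

\begin{thmB}
The conclusion of Theorem~A holds for every dominant polynomial mapping of $\C^d$ such that $\la_2<\la_1^2$ and $\la_1$ is not an algebraic number of degree at most $d-2$.
\end{thmB}

In dimension three, the last condition says that $\la_1$ is irrational. Our final result shows that it cannot be dropped, and that the constant $1$ in the inequality $\la_3/\la_1<1$ is optimal.

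\begin{thmC}
For every $m\ge1$ there is a dominant polynomial mapping of $\C^{2m+1}$ with $\la_1\in\Z$, $\la_2<\la_1^2$ and $\la_3=5^{1/m}\la_1$, no iterate of which is algebraically stable on a $\Q$-factorial compactification dominating $\P^{2m+1}$.
\end{thmC}

These maps are monomial, and the obstruction is the one found by Hasselblatt and Propp~\cite{HP}.

Some questions are left open. We do not know whether Theorem~A holds when $d=3$ and $\la_2=\la_1^2$, or when $\la_3=\la_1$. In the plane, \cite{FJ2} obtains the composition rule with only one of the two exponents large, and obtains a smooth model for an iterate. We prove neither refinement in higher dimension.

\smallskip
Following~\cite{FJ1,FJ2}, we study the action of $F$ on valuations centered at infinity. When $\la_2<\la_1^2$, Dang and Favre~\cite{DaF} proved that $\deg(F^n)/\la_1^n$ converges and, for proper maps, constructed an \emph{eigenvaluation} $\nu_*$. Abboud and Xie~\cite{AX} later removed the properness assumption from their work; see also~\cite{Ab} for affine surfaces. In the plane, the passage from $\nu_*$ to a stable model relies on the tree structure of the space of valuations and on curves with one place at infinity. We replace these tools by two new steps.

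The first is local. Using multiplier ideals, we find divisors whose entire orbits stay close to $\nu_*$, and deduce that high iterates of $F$ are regular at the center of $\nu_*$ on any sufficiently fine model. The second is global. A fine model obtained from resolution of singularities may contain divisors that are not attracted to $\nu_*$, and we have no control over their orbits. We show that each blowup in the resolution can be truncated so that such divisors never appear, while the model remains fine near $\nu_*$. The truncation is what creates quotient singularities.

\smallskip
Section~\ref{s:geom} collects background material. The truncation is carried out in Section~\ref{s:tight}, which involves no dynamics. Section~\ref{s:dyn} treats the eigenvaluation and the local step, and Section~\ref{s:stab} constructs the stable models. Theorems~A and~B are deduced in Section~\ref{s:AB}, and Theorem~C is proved in Section~\ref{s:C}.

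\section{Divisors and valuations at infinity}\label{s:geom}

\subsection{Compactifications}
Let $R=\C[x_1,\dots,x_d]$. We write $L$ for the hyperplane at infinity in $\P^d$ and for its pullback to any compactification $X$. The \emph{primes} of $X$ are the irreducible components of $X\setminus\C^d$. They form a basis of the divisor class group.

Suppose that $Y$ is a smooth compactification whose primes have simple normal crossings. A \emph{stratum} is a connected component of an intersection of primes. An ideal sheaf is \emph{monomial} if it is locally generated by monomials in equations of the primes. A \emph{toroidal modification} $Y'\to Y$ is the modification given by a regular projective subdivision of the cone complex of $(Y,Y\setminus\C^d)$, see~\cite{KKMS}. It is the blowup of a monomial ideal, and $Y'$ is again smooth with simple normal crossings at infinity.

\begin{defi}
A compactification is \emph{admissible} if it is obtained from $\P^d$ by finitely many operations of the following two kinds: toroidal modifications, and blowups of smooth irreducible subvarieties at infinity having normal crossings with the primes.
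\end{defi}

By Hironaka's theorem, an ideal cosupported at infinity becomes invertible after finitely many blowups of the second kind. Thus any two compactifications are dominated by an admissible one. Likewise, a polynomial map $\C^d\to\C^l$ extends to a morphism from some admissible compactification to $\P^l$.

\subsection{Valuations}
A \emph{valuation} is a real valuation on the fraction field of $R$, trivial on $\C$. It is \emph{centered at infinity} if $\nu(L)=\max\{0,-\nu(x_1),\dots,-\nu(x_d)\}$ is positive, and \emph{normalized} if $\nu(L)=1$. A prime $E$ defines the normalized valuation $\nu_E=\ord_E/\ord_E(L)$. Every normalized divisorial valuation arises in this way on an admissible compactification. We write $\mu\le\nu$ if $\mu(P)\le\nu(P)$ for all $P\in R$. For example, $-\deg\le\nu$ for every normalized $\nu$.

We use the topology of pointwise convergence. For every nonzero ideal sheaf $\fa$ on a projective model, $\nu\mapsto\nu(\fa)$ is continuous. Centers are understood as scheme-theoretic points. If $\nu_n\to\nu$, continuity shows that the center of $\nu_n$ lies in the closure of the center of $\nu$ for large $n$.

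\begin{lem}\label{l:fine}
Let $\nu$ be a normalized valuation and $f\ne0$ a rational function. On every compactification dominating a suitable admissible one, the divisor of $f$ is supported at infinity near the center of $\nu$, and $f$ is regular at that center if $\nu(f)\ge0$.
\end{lem}
\begin{proof}
Write $f=s_1/s_2$, where $s_1,s_2$ are forms of the same degree. Let $\fa_i$ be the ideal of $s_i$ on $\P^d$, and take $M>\max_i\nu(\fa_i)$. Make the ideals $\fa_i+\cO(-ML)$ and their sum invertible. In the local ring at the center of $\nu$, a principal ideal is generated by any of its elements of least value. So the first two ideals are generated there by $s_1$ and $s_2$, and the third by $s_2$ if $\nu(f)\ge0$.
\end{proof}

\subsection{Dual complexes}
Let $Y$ be admissible. We denote by $\Delta(Y)$ the set of normalized valuations that are monomial, at the generic point of a stratum, in equations of the primes containing that stratum. It is a compact polyhedral complex whose vertices are the $\nu_E$. For a normalized valuation $\nu$, let $r_Y\nu\in\Delta(Y)$ be the monomial valuation with weights $\nu(E)$ along the smallest stratum containing the center of $\nu$. The following facts are standard, see~\cite[\S\S3--4]{JM} and~\cite{KKMS}.
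\begin{itemize}
\item[(D1)] The map $r_Y$ is a continuous retraction, $r_Y\nu\le\nu$, and $r_Y\nu$ agrees with $\nu$ on monomial ideals.
\item[(D2)] A toroidal modification subdivides $\Delta(Y)$ and does not change $r_Y$. It can be chosen to have arbitrarily small mesh, to dominate a given toroidal modification, and to make given monomial ideals invertible.
\item[(D3)] Let $D$ be a simple normal crossing divisor at infinity on a smooth compactification dominated by $Y$. Then $\Delta(Y)$ contains all normalized valuations that are monomial with respect to $D$.
\end{itemize}

We also need the following estimate of Boucksom, Favre and Jonsson.

\begin{thm}[{\cite[Corollary~C]{BFJ2}}]\label{t:lip}
For nonconstant $P\in R$, the functions $\nu\mapsto\nu(P)/\deg P$ are Lipschitz on $\Delta(Y)$, with a constant independent of $P$.
\end{thm}

In~\cite{BFJ2} the intersections of primes are assumed irreducible. This is achieved by a barycentric subdivision.

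\section{Tight compactifications}\label{s:tight}

In this section we fix a normalized valuation $\nu_*$ and a set $\cG$ of normalized valuations such that
\begin{itemize}
\item[(G1)] $\cG$ contains every normalized $\mu$ with $\mu\le\nu_*$;
\item[(G2)] $\cG\cap\Delta(Y)$ is open in $\Delta(Y)$ for every admissible $Y$.
\end{itemize}
Borrowing a word from~\cite{FJ2}, where the role of $\cG$ is played by a subtree of valuations, we call a compactification \emph{tight} if $\nu_E\in\cG$ for all its primes $E$.

\begin{thm}\label{t:tight}
For every admissible $Y$ there are a toroidal modification $Y'\to Y$ and a tight compactification $X$ with abelian quotient singularities, such that $Y'\dashrightarrow X$ is an open embedding near the closure of the center of $\nu_*$.
\end{thm}

\subsection{Proof of Theorem~\ref{t:tight}}
Call a compactification \emph{locally toric} if each point has a Zariski neighborhood with an \'etale map to a toric variety, such that the part at infinity is the preimage of a union of toric divisors, and the rays of the remaining toric divisors are linearly independent.

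For $Y$ admissible, let $W(Y)$ be the union of the primes containing the center of $\nu_*$. Say that $Y$ is \emph{attainable} if there is a tight, locally toric compactification $X$ such that $Y\dashrightarrow X$ is an open embedding near $W(Y)$. Consider the property
\begin{itemize}
\item[(P)] every toroidal modification of $Y$ is dominated by an attainable toroidal modification of $Y$.
\end{itemize}

\begin{lem}\label{l:step}
Let $Y^+\to Y$ be the blowup of a smooth irreducible subvariety $C$ at infinity having normal crossings with the primes. If $Y$ satisfies~(P), then so does $Y^+$.
\end{lem}

\begin{lem}\label{l:small}
A locally toric compactification has a small projective modification with abelian quotient singularities that is an isomorphism over the smooth locus.
\end{lem}

Since $-\deg\le\nu_*$, the compactification $\P^d$ is tight. It has no nontrivial toroidal modification, so it satisfies~(P). This property clearly passes to toroidal modifications. By Lemma~\ref{l:step} it holds for every admissible $Y$. The closure of the center of $\nu_*$ on $Y'$ lies in $W(Y')$, and a small modification creates no new primes. Hence Lemma~\ref{l:small} completes the proof of the theorem.\qed

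\subsection{Proof of Lemma~\ref{l:step}}
We may assume that $C$ is not a stratum, since otherwise the blowup is toroidal. Let $\eta$ be the center of $\nu_*$ on $Y$, and let $S$ be the smallest stratum containing $\eta$. The intersection $C\cap S$ is smooth. Let $C'$ be the union of its components that do not contain $\eta$. Set
\begin{equation*}
s=r_Y\nu_*,\qquad \tau=\nu_*(I_C).
\end{equation*}
Locally, $I_{C'}$ is either trivial or equal to $I_C+I_S$. So both $I_C$ and $I_{C'}$ become monomial on $Y^+$.

\smallskip\emph{Step 1: a region contained in $\cG$.}
Let $\cK_0$ be the set of $\mu\in\Delta(Y^+)$ with $r_Y\mu=s$, $\mu(I_C)\le\tau$ and $\mu(I_{C'})=0$. We claim that every $\mu\in\cK_0$ satisfies $\mu\le\nu_*$.

If $\mu(I_C)=0$, then $\mu\in\Delta(Y)$, so $\mu=s\le\nu_*$. Otherwise $\mu$ is centered at a stratum inside the exceptional divisor. The image of such a stratum in $Y$ is a component of the intersection of $C$ with some primes. Since $r_Y\mu=s$ and $\mu(I_{C'})=0$, this image is the component of $C\cap S$ containing $\eta$.

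Near $\eta$, let $z_i$ be equations of the primes containing $S$. Write $C$ as the zero set of some of the $z_i$ and of further coordinates $y_j$. The charts of the blowup show that $\mu$ is monomial in $(z,y)$, with
\begin{equation*}
\mu(z_i)=\nu_*(z_i),\qquad \mu(y_j)=\mu(I_C)\le\tau\le\nu_*(y_j).
\end{equation*}
The valuation ideals of $\mu$ in $\cO_{Y,\eta}$ are generated by monomials in $(z,y)$, so $\mu\le\nu_*$ on $\cO_{Y,\eta}$. Every polynomial is an element of this ring divided by a monomial in $z$. The claim follows.

Now let $\Omega$ be a closed neighborhood of $s$ in $\Delta(Y)$, let $c>\tau$ be rational, and put $\fc=I_CI_{C'}^a$ with $a\ge1$. Consider the compact set
\begin{equation*}
\cK=\{\mu\in\Delta(Y^+)\ |\ r_Y\mu\in\Omega,\ \mu(\fc)\le c\}.
\end{equation*}
As $\Omega$ shrinks to $s$, $c$ decreases to $\tau$ and $a\to\infty$, these sets decrease to $\cK_0$. By (G1) and (G2) we may fix $\Omega$, $c$ and $a$ so that $\cK\subset\cG$. Note that $\nu_*(\fc)=\tau$.

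\smallskip\emph{Step 2: the truncated blowup.}
By~(P), there is an attainable toroidal modification $Y'\to Y$ of arbitrarily small mesh. If a normalized valuation $\mu$ is centered in $W(Y')$, then $r_Y\mu$ and $s$ lie in faces of $\Delta(Y')$ with a common vertex. We may therefore assume that $r_Y\mu\in\Omega$ for all such $\mu$. Let $X$ be a tight, locally toric compactification that agrees with $Y'$ near $W(Y')$.

On $Y'$ define
\begin{equation*}
D=c\sum_{E\subset W(Y')}\ord_E(L)\,E.
\end{equation*}
Then $0\le D\le cL$ and $\nu_*(D)=c$. Choose $N\ge1$ such that $ND$ is integral, and let $Y^\sharp\to Y'$ be the normalized blowup of
\begin{equation*}
J=\fc^N\cO_{Y'}+\cO_{Y'}(-ND).
\end{equation*}
Write $J\cO_{Y^\sharp}=\cO(B-ND)$. Then $B$ is an effective Cartier divisor lying over $W(Y')$, and for every valuation $\mu$,
\begin{equation}\label{e:B}
\mu(B)=N\max\{0,\mu(D)-\mu(\fc)\}.
\end{equation}
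In particular $\nu_*(B)=N(c-\tau)>0$.

\smallskip\emph{Step 3: restoring the model near $\nu_*$.}
By (D2), every sufficiently fine toroidal modification $Y''$ of $Y^+$ admits a morphism $\pi:Y''\to Y^\sharp$. The function $\mu\mapsto\mu(B)$ is continuous on $\Delta(Y^+)$, and by (D1) applied on $Y''$ it is positive at $r_{Y^+}\nu_*$. So if the mesh of $Y''$ is small, every prime meeting $W(Y'')$ occurs in $\pi^*B$. We show that any such $Y''$ is attainable, which will prove the lemma.

Choose an effective divisor $A$ at infinity on $Y''$ such that $-A$ is $\pi$-ample. After replacing $A$ by a multiple, $\pi$ is the blowup of $\fa=\pi_*\cO(-A)$, and $\fa\cO_{Y''}=\cO(-A)$. Let $U\subset Y''$ be the complement of the primes that do not meet $W(Y'')$. Choose $M$ so that $M\pi^*B\ge A$ on $U$. Let $Y^\flat\to Y^\sharp$ be the normalized blowup of $\fa+\cO(-MB)$.

On $U$ this ideal equals $\cO(-A)$. We thus get a morphism from $U$ to the open subset $U^\flat\subset Y^\flat$ where the ideal is generated by $\fa$. On $U^\flat$ the ideal $\fa$ is invertible, so there is also a morphism $U^\flat\to Y''$. The two morphisms are inverse to each other as birational maps. Hence $U\to Y^\flat$ is an open embedding.

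The two ideals that we have blown up are trivial away from $W(Y')$, which is a closed subset of $X$. We may therefore perform the same two normalized blowups on $X$. This gives a compactification $X^\flat$ that agrees with $Y^\flat$ over a neighborhood of $W(Y')$, and with $X$ over the complement of $W(Y')$. Since $W(Y'')$ lies over $W(Y')$, the map $Y''\dashrightarrow X^\flat$ is an open embedding near $W(Y'')$.

\smallskip\emph{Step 4: $X^\flat$ is tight.}
Let $\mu$ be the normalized valuation of a prime of $X^\flat$ that is exceptional over $X$. It suffices to prove $\mu\in\cK$. The ideal $\cO(-A)+\cO(-M\pi^*B)$ is monomial on $Y''$. So $Y^\flat$ is dominated by a toroidal modification of $Y^+$, and $\mu\in\Delta(Y^+)$. As $\mu$ is centered in $W(Y')$, we have $r_Y\mu\in\Omega$. Since $\mu(D)\le c$, it remains to see that $\mu(\fc)\le\mu(D)$.

If $\mu$ is exceptional over $Y^\sharp$, then $\mu(B)>0$, and we use~\eqref{e:B}. Otherwise $\mu$ comes from an exceptional prime of $Y^\sharp\to Y'$. Suppose that $\mu(\fc)>\mu(D)$, and let $z$ be a local equation of $ND$. On the blowup of $J$, the center of $\mu$ then lies in the chart with coordinates $f/z$, $f\in\fc^N$, in the locus where all these coordinates vanish. That locus embeds in $Y'$. As normalization is finite, the centers of $\mu$ on $Y^\sharp$ and on $Y'$ have the same dimension, a contradiction.

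\smallskip\emph{Step 5: $X^\flat$ is locally toric.}
Near any point of $Y$, choose \'etale coordinates in which $C$ and the primes, when present, are coordinate subspaces. Shrink the neighborhood so that all coordinate subspaces have irreducible preimages. Over this neighborhood, $Y'$ and $Y''$ are pullbacks of toric modifications of affine space. The ideal $\fc$ and the divisors $D$ and $A$ are pullbacks of torus invariant ones.

Normalized blowups and direct images commute with \'etale base change. Hence $Y^\sharp$, $B$, $\fa$ and $Y^\flat$ are pullbacks of toric objects too. The map $Y^\flat\to Y$ is an isomorphism over $\C^d$, so the toric divisors that are not at infinity are strict transforms of coordinate hyperplanes. Their rays are linearly independent. Thus $Y^\flat$ is locally toric, and so is $X^\flat$.\qed

\subsection{Proof of Lemma~\ref{l:small}}
Let $E$ be a prime of a locally toric compactification $X$. Toric divisors are normal, so near any of its points $E$ is the preimage of a single toric divisor. It follows that $\bigoplus_{l\ge0}\cO_X(-lE)$ is finitely generated, and that its relative Proj is locally the pullback of a small toric modification. This modification is projective and locally toric, is an isomorphism over the smooth locus, and makes $E$ $\Q$-Cartier. Applying this to the primes in turn, we make them all $\Q$-Cartier.

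Now consider the cone attached to a point in a toric chart. For each of its rays at infinity, the $\Q$-Cartier condition provides a linear form that is nonzero on this ray and zero on all other rays of the cone. A linear relation among the rays therefore involves no ray at infinity, and so is trivial. Thus the cone is simplicial, and the point is an abelian quotient singularity.\qed

\section{Dynamics on valuations when $\la_2<\la_1^2$}\label{s:dyn}

Let $F:\C^d\to\C^d$ be a dominant polynomial mapping. We also write $F$ for the induced rational selfmap of any compactification. Let $H$ be an ample divisor on an admissible $Y$, and let $\phi_n$ be the second projection from the graph of $F^n$. Then
\begin{equation*}
\la_p=\lim_{n\to\infty}(\phi_n^*H^p\cdot H^{d-p})^{1/n}.
\end{equation*}
These limits exist, do not depend on $(Y,H)$, are at least $1$, and form a log-concave sequence, see~\cite{DS} and~\cite[\S1.3]{DaF}.

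In this section and the next we assume $\la_2<\la_1^2$ and write $\la=\la_1>1$. Submultiplicativity gives $\deg F^n\ge\la^n$.

\subsection{The eigenvaluation}
Set $F_*\nu(f)=\nu(f\circ F)$ and
\begin{equation*}
G(\nu)=\limsup_{n\to\infty}\la^{-n}F^n_*\nu(L).
\end{equation*}
The next result is a form of the spectral gap theorem of Dang and Favre~\cite{DaF}, which extends~\cite{BFJ1}. We include a proof of the version we need. Like theirs, it rests on the Hodge index theorem.

\begin{thm}\label{t:eigen}
The sequence $\la^{-n}\deg F^n$ converges to a positive number. The valuations $F^n_*(-\deg)/\deg F^n$ converge to a normalized valuation $\nu_*$ with $F_*\nu_*=\la\nu_*$. If $\nu$ is a divisorial valuation centered at infinity and $G(\nu)>0$, then
\begin{equation*}
\la^{-n}F^n_*\nu\to G(\nu)\nu_*.
\end{equation*}
\end{thm}
\begin{proof}
For a tuple $P=(P_1,\dots,P_l)$ of polynomials, let $D(P)$ be the pullback of the hyperplane at infinity of $\P^l$ to an admissible compactification on which $P$ is a morphism. This divisor is nef, and $\nu(D(P))=\max\{0,-\nu(P_1),\dots,-\nu(P_l)\}$. Fix $P$ and put $a_n=D(P\circ F^n)$ and $b_n=D(F^n)$. Then $a_n\le(\deg P)b_n$.

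Let $E$ be a prime of an admissible $Y$, and let $H$ be ample on $Y$. For divisors on admissible compactifications above $Y$, set
\begin{equation*}
q(a,b)=(a\cdot b\cdot H^{d-2}),\qquad h(a)=q(a,H).
\end{equation*}
Suppose that $\xi$ is an $\R$-divisor at infinity with $h(\xi)=0$. It is the $q$-orthogonal sum of the pullback of its image $\xi_Y$ on $Y$ and an exceptional divisor. Both summands are orthogonal to $H$, so the Hodge index theorem gives $-q(\xi_Y,\xi_Y)\le-q(\xi,\xi)$. On $Y$, the form $q$ is negative definite on $H^\perp$, and the primes form a basis of the N\'eron--Severi space. Hence $\ord_E(\xi)^2\le-c\,q(\xi,\xi)$, where $c$ depends only on $Y$ and $H$.

Take $\xi=a_n-t_nb_n$, where $t_n=h(a_n)/h(b_n)\le\deg P$. By nefness,
\begin{equation*}
-q(\xi,\xi)\le2t_nq(a_n,b_n)\le2(\deg P)^2q(b_n,b_n).
\end{equation*}
Choosing $\sqrt{\la_2}<\rho_0<\rho<\la$, we obtain
\begin{equation}\label{e:hodge}
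\ord_E(a_n)=e_nh(a_n)+O(\rho_0^n),\qquad e_n:=\ord_E(b_n)/h(b_n).
\end{equation}
The ratio $h(b_n)/\deg F^n$ lies between two positive constants. For $P=F$ we have $a_n=b_{n+1}$, and \eqref{e:hodge} gives $e_{n+1}-e_n=O((\rho_0/\la)^n)$. So $e_n$ converges at this rate to some $e\ge0$. Returning to a general $P$, we get $\ord_E(a_n)=e\,h(a_n)+O(\rho^n)$.

When $E$ is the strict transform of the hyperplane at infinity, $e>0$ and $\ord_E(a_n)=\deg(P\circ F^n)$. Comparing with this prime, we find for each divisorial $\nu$ at infinity a number $\gamma(\nu)\ge0$, independent of $P$, such that
\begin{equation}\label{e:prop}
\nu(D(P\circ F^n))=\gamma(\nu)\deg(P\circ F^n)+O(\rho^n).
\end{equation}
For the divisorial valuation $\nu=F_*(-\deg)$ this reads
\begin{equation*}
\deg(P\circ F^{n+1})=\gamma\deg(P\circ F^n)+O(\rho^n).
\end{equation*}
Taking $P$ to be the identity shows that $\gamma=\la$. Therefore $\la^{-n}\deg(P\circ F^n)$ converges for every $P$. This proves the first two assertions, and shows that $\nu_*\le0$ on nonzero polynomials.

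Finally let $G(\nu)>0$. By~\eqref{e:prop}, $\la^{-n}\nu(P\circ F^n)\to G(\nu)\nu_*(P)$ for every polynomial with $\nu_*(P)<0$. Choose $i$ with $\nu_*(x_i)=-1$. Any nonzero polynomial $P$ is the quotient of the two such polynomials $x_iP$ and $x_i$, so the convergence holds in general.
\end{proof}

From now on we take
\begin{equation*}
\cG=\{\nu\text{ normalized}\ |\ G(\nu)>0\}.
\end{equation*}
If $\mu\le\nu_*$, then $G(\mu)\ge G(\nu_*)=1$, which gives (G1). By Theorem~\ref{t:lip} and the bound $\deg F^n=O(\la^n)$, the functions $\nu\mapsto\la^{-n}F^n_*\nu(L)$ are uniformly bounded and uniformly Lipschitz on each $\Delta(Y)$. So $G$ is continuous there, which gives (G2). Thus Theorem~\ref{t:tight} applies, and \emph{every prime of a tight compactification is attracted to $\nu_*$}.

\subsection{Regularity at the center}
Let $\cO_*$ be the valuation ring of $\nu_*$. For a compactification $Y$, let $\eta_Y$ be the center of $\nu_*$, and let $O(Y)\subset\cO_*$ be the local ring at $\eta_Y$. The units of $O(Y)$ are its elements of value zero. The map $F^n:Y\dashrightarrow Y$ is regular at $\eta_Y$ exactly when $F^{n*}O(Y)\subset O(Y)$, and it then fixes $\eta_Y$.

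\begin{prop}\label{p:reg}
There is an admissible $Y_*$, whose primes through $\eta_{Y_*}$ satisfy $G>0$, such that for every $h\in\cO_*$ we have $h\circ F^n\in O(Y_*)$ for all large $n$. Consequently, if $O(X)\supset O(Y_*)$, then $F^n:X\dashrightarrow X$ is regular at $\eta_X$ for all large $n$.
\end{prop}

The proof uses an approximation of $\nu_*$ that is uniform in the degree.

\begin{lem}\label{l:approx}
Let $\e>0$. Every compactification is dominated by an admissible $Y$ such that
\begin{equation*}
|\nu_E(P)-\nu_*(P)|\le\e\deg P
\end{equation*}
for all nonzero $P\in R$ and all primes $E$ containing $\eta_Y$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
The value group of $\nu_*$ has finite rational rank, and its residue field has finite transcendence degree. By Lemma~\ref{l:fine} there is an admissible $Y_0$ with two properties. First, the numbers $\nu_*(E)$, for primes $E\ni\eta_{Y_0}$, span the value group over $\Q$. Second, the residue field of $\cO_*$ is algebraic over that of $O(Y_0)$.

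Choose $i$ with $\nu_*(x_i)=-1$, so that $1/x_i$ is a local equation of $L$ at $\eta_{Y_0}$. Put $\cA=O(Y_0)[x_i]$. This ring contains $R$, and the local equations of the primes are units in it. Given $P/Q\in\cO_*$ with $P,Q\in R$, there are $l\ge1$ and a unit $u$ of $\cA$ with $\nu_*(uQ^l)=0$. Writing $P/Q=uPQ^{l-1}/(uQ^l)$, we see that
\begin{equation}\label{e:loc}
\cO_*=\{a/b\ |\ a,b\in\cA\cap\cO_*,\ \nu_*(b)=0\}.
\end{equation}
For each $h\in\cA\cap\cO_*$, choose a monic polynomial $\pi_h$ over $O(Y_0)$ such that $f_h=\pi_h(h)$ satisfies $\nu_*(f_h)>0$; we allow $f_h=0$. For any admissible $Y$ and any $n\ge0$ we have the following implication.
\begin{itemize}
\item[($*$)] If $F^{n*}O(Y_0)\subset O(Y)$, and $\ord_E(f_h\circ F^n)\ge0$ for all primes $E\ni\eta_Y$, then $h\circ F^n\in O(Y)$.
\end{itemize}
Indeed, $h\circ F^n\in O(Y)[x_i\circ F^n]$, so its poles through $\eta_Y$ are at infinity. It is integral over the local ring of each prime $E\ni\eta_Y$, so it has no pole there either.

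By Lemma~\ref{l:fine}, there is an admissible $Y_1$ dominating $Y_0$ with $F^*O(Y_0)\subset O(Y_1)$. By~\eqref{e:loc}, there are $h_1,\dots,h_r\in\cA\cap\cO_*$ such that $O(Y_1)$ lies in the localization of $\C[h_1,\dots,h_r]$ at its elements of value zero.

Let $Y_*$ dominate $Y_1$ and be given by Lemma~\ref{l:approx}. Since $\deg F^n=O(\la^n)$, there is a constant $c$, independent of $\e$, such that
\begin{equation*}
|\la^{-n}\nu_E(P\circ F^n)-\nu_*(P)|\le c\,\e\deg P
\end{equation*}
for all $n\ge0$, all nonzero $P\in R$ and all primes $E\ni\eta_{Y_*}$. For $\e$ small, these primes therefore satisfy $G(\nu_E)>0$, and $\ord_E(f_{h_j}\circ F^n)>0$ for every $j$ and \emph{every} $n\ge0$.

We now prove by induction that $F^{n*}O(Y_0)\subset O(Y_*)$ for all $n\ge0$. This is clear for $n=0$. If it holds for $n$, then ($*$) gives $h_j\circ F^n\in O(Y_*)$ for all $j$. Pullback by $F$ preserves the elements of value zero, so $F^{n*}O(Y_1)\subset O(Y_*)$. As $F^*O(Y_0)\subset O(Y_1)$, the statement follows for $n+1$.

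Finally let $h\in\cA\cap\cO_*$ be arbitrary. By Theorem~\ref{t:eigen}, $\ord_E(f_h\circ F^n)>0$ for large $n$ and all $E\ni\eta_{Y_*}$. So $h\circ F^n\in O(Y_*)$ by ($*$). By~\eqref{e:loc}, the same holds for every $h\in\cO_*$. The last assertion follows because $O(X)$ is the localization of a finitely generated algebra at its elements of value zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:approx}]
We use approximation by multiplier ideals, in the manner of~\cite{DEL,ELS}. Put $\nu_n=F^n_*(-\deg)/\deg F^n$, and write $F^n_*(-\deg)=e\ord_{E_n}$ for a prime $E_n$ of some admissible $Y_n$. Let $\omega=dx_1\wedge\dots\wedge dx_d$. The ramification formula gives
\begin{equation*}
e\,(1+\ord_{E_n}\omega)=-d-\deg\det DF^n<0.
\end{equation*}
The divisor of $\omega$ on $Y_n$ is $K_{Y_n/\P^d}-(d+1)L$. Hence
\begin{equation}\label{e:disc}
1+\ord_{E_n}K_{Y_n/\P^d}\le(d+1)\ord_{E_n}(L).
\end{equation}

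Fix $m\ge1$. Let $P$ have degree $l\ge1$, and let $D$ be the divisor of its homogenization on $\P^d$. Then $\nu(D)=l+\nu(P)$ for normalized $\nu$. Let $\cJ$ be the multiplier ideal of $\frac mlD$. We use three facts about it.

First, the definition of $\cJ$ and~\eqref{e:disc} give $\nu_n(\cJ)\ge\frac ml\nu_n(D)-(d+1)$. In the limit,
\begin{equation*}
\nu_*(\cJ)\ge\tfrac ml\nu_*(D)-(d+1).
\end{equation*}
Second, subadditivity~\cite{DEL} gives $\cO(-mD)\subset\cJ^l$. So $\nu(\cJ)\le\frac ml\nu(D)$ for every $\nu$. Third, Nadel's vanishing theorem gives $H^i(\P^d,\cJ(m-i))=0$ for $i>0$, so $\cJ(m)$ is globally generated, see~\cite[\S9.4]{La}. Thus, for normalized $\nu$, the number $\nu(\cJ)$ depends only on the restriction of $\nu$ to the space $R_m$ of polynomials of degree at most $m$.

Choose a basis of $R_m$ adapted to the filtration by $\nu_*$. By Lemma~\ref{l:fine}, there is an admissible $Y$, dominating the given compactification, such that $s=r_Y\nu_*$ agrees with $\nu_*$ on this basis. Then $s\ge\nu_*$ on $R_m$, and equality holds by (D1). So $s(\cJ)=\nu_*(\cJ)$ for every $P$, and the first two facts yield
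\begin{equation*}
0\le\nu_*(P)-s(P)\le\frac{d+1}{m}\deg P.
\end{equation*}
Take $m\ge2(d+1)/\e$. Then replace $Y$ by a toroidal modification of small mesh, which does not change $s$. By Theorem~\ref{t:lip}, we get $|\nu_E(P)-s(P)|\le\frac\e2\deg P$ for all primes $E\ni\eta_Y$.
\end{proof}

\subsection{The dimension of the center}
Let $k$ be the transcendence degree over $\C$ of the residue field of $\nu_*$. Let $Y$ be an admissible compactification dominating $Y_*$, with a prime $E\ni\eta_Y$ such that $G(\nu_E)>0$. For example, we can take $Y=Y_*$. The closure $Z$ of $\eta_Y$ has dimension $k$, by the choice of $Y_0$ above. For large $n$, the map $F^n$ restricts to a dominant rational map $g_n:Z\dashrightarrow Z$.

\begin{prop}\label{p:dim}
If $k\ge1$, then $\la_2\ge\la_1$. If $k\ge2$, then $\la_3\ge\la_1$. If $k=1$, then $\deg g_n=o(\la^n)$.
\end{prop}
\begin{proof}
Choose irreducible varieties $E=V_{d-1}\supset\dots\supset V_k=Z$ with $\dim V_i=i$. Choose $H$ so ample that each $V_{i-1}$ lies in a member of $|H|$ not containing $V_i$. For large $n$ the graph of $F^n$ is isomorphic to $Y$ near $\eta_Y$, so each $V_i$ has a strict transform $\hat V_i$ in the graph. The class $H\cdot\hat V_i-\hat V_{i-1}$ is effective. The effective divisor $\phi_n^*L$ contains $\hat V_{d-1}$ with multiplicity $F^n_*\ord_E(L)\ge c\la^n$, for some $c>0$. Since $H$ and $\phi_n^*H$ are nef, we get for $1\le p\le k$
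\begin{equation*}
(\phi_n^*L\cdot\phi_n^*H^p\cdot H^{d-p-1})\ge c\la^n(\hat V_k\cdot\phi_n^*H^p\cdot H^{k-p}).
\end{equation*}
The left side is $O((\la_{p+1}+\e)^n)$ for every $\e>0$. The intersection number on the right is a positive integer, because both $H$ and $\phi_n^*H$ are nef and big on $\hat V_k$. Hence $\la_{p+1}\ge\la$. When $k=p=1$, this number is $(H\cdot Z)\deg g_n$, and the last assertion follows from $\la_2<\la^2$.
\end{proof}

\section{Stability when the center has dimension at most one}\label{s:stab}

We can now prove the geometric statement behind Theorems~A and~B.

\begin{thm}\label{t:stab}
Assume $\la_2<\la_1^2$ and $k\le1$. Then there are a compactification $X$ with abelian quotient singularities, a smooth irreducible projective subvariety $Z\subset X\setminus\C^d$ of dimension $k$ in the smooth locus of $X$, and an integer $n_0$ with the following property. For every prime $E$ of $X$ and all $n,j\ge n_0$, the center of $F^n_*\ord_E$ lies in $Z$, and $F^j:X\dashrightarrow X$ is regular at this center.
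\end{thm}

We begin with a remark valid in both cases. Let $X$ be tight and smooth at $\eta_X$, with $O(X)\supset O(Y_*)$. Let $\fm$ be the maximal ideal of $O(X)$, and let $E\ni\eta_X$ be a prime. For each of finitely many generators $y$ of $\fm$, and for $n$ large, $y\circ F^n$ lies in $O(X)$ by Proposition~\ref{p:reg}. By Theorem~\ref{t:eigen}, it vanishes along $E$ to order at least $c\la^n$, for some $c>0$. Therefore
\begin{equation}\label{e:super}
F^{n*}\fm\subset\fm^{\lceil c\la^n\rceil}\quad\text{for all large $n$.}
\end{equation}

\subsection{The case of a point}
Suppose $k=0$. Apply Theorem~\ref{t:tight} to $Y_*$. We get a tight compactification $X$ on which $\eta_X$ is a smooth closed point, with $O(X)\supset O(Y_*)$. All high iterates of $F$ are regular at this point, and it is superattracting by~\eqref{e:super}. For every prime $E$, the valuations $\la^{-n}F^n_*\ord_E$ converge to a positive multiple of $\nu_*$. They are therefore centered at $\eta_X$ for large $n$. This proves the theorem for $k=0$.

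\subsection{The case of a curve}
Suppose $k=1$. As in~\cite[\S4]{FJ2}, we have to remove the indeterminacy at periodic points of the curve. Here we must also make sure that the new primes belong to $\cG$.

We first arrange that the curve is smooth. By a toroidal modification of $Y_*$, we make the numbers $\nu_*(E)$, for the primes $E$ through the center, linearly independent over $\Q$. To do so, subdivide along the smallest rational linear subspace containing the weight vector of $r_{Y_*}\nu_*$. Next, blow up closed points until the closure of the center is a smooth curve. Call the result $Y$, and let $Y'\to Y$ and $X$ be given by Theorem~\ref{t:tight}.

By linear independence, the open faces of $\Delta(Y')$ and $\Delta(Y)$ containing $r_Y\nu_*$ have the same dimension. The corresponding open strata are thus isomorphic. So the closure $Z$ of $\eta_{Y'}$ maps birationally onto a smooth curve, and is itself smooth. We identify neighborhoods of $Z$ in $Y'$ and in $X$.

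By Propositions~\ref{p:reg} and~\ref{p:dim} and by~\eqref{e:super}, there is $N\ge1$ such that for $n\ge N$ the map $F^n$ is regular at $\eta_X$ and
\begin{equation}\label{e:order}
F^{n*}\fm\subset\fm^{1+\deg g_n}.
\end{equation}
The maps $g_n:Z\to Z$, $n\ge N$, are finite morphisms with $g_{n+j}=g_n\circ g_j$.

Let $I\subset Z$ be the finite set of points at which some $F^j$, $N\le j<2N$, is not regular. The \emph{orbit} of $z\in Z$ is $\{z\}\cup\{g_n(z)\ |\ n\ge N\}$. Let $\Sigma$ be the union of those orbits of points of $I$ that are finite. Then $\Sigma$ is finite, and $g_n(\Sigma)\subset\Sigma$ for all $n\ge N$.

At each $z\in\Sigma$ choose regular parameters $(w,y_1,\dots,y_{d-1})$ with $Z=\{y=0\}$. For $M\ge1$, let $X_M\to X$ be the blowup of the ideals $(w^M,y_1,\dots,y_{d-1})$ at these points. In the charts where some $y_i$ generates the ideal, $X_M$ is \'etale locally the product of a smooth variety and a cyclic quotient surface singularity $\{w^M=y_iu\}$. The remaining chart is smooth, with coordinates $w$ and $y'_i=y_i/w^M$. The strict transform of $Z$ meets the exceptional divisor only at the origin $z'$ of this chart. We identify this strict transform with $Z$.

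\begin{lem}\label{l:periodic}
For $M$ large, $X_M$ is tight, and the maps $F^j:X_M\dashrightarrow X_M$, $N\le j<2N$, are regular at the points of $\Sigma$.
\end{lem}

Granting the lemma, we show that $X_M$ has the property in Theorem~\ref{t:stab}. The maps $F^j$, $N\le j<2N$, are regular on $X_M$ at all points of $Z$ outside the finite set
\begin{equation*}
I'=\Bigl(I\cup\bigcup_{N\le j<2N}g_j^{-1}(\Sigma)\Bigr)\setminus\Sigma.
\end{equation*}
Let $E$ be a prime of $X_M$, and let $z_n$ be the center of $F^n_*\ord_E$ on $X_M$. Let $\Gamma$ be the closure of the graph of $(F^N,\dots,F^{2N-1})$. The closure of the center of $\nu_*$ on $\Gamma$ is a curve mapping isomorphically onto $Z$, and the other projections restrict to the maps $g_j$ on it. By tightness and Theorem~\ref{t:eigen}, $F^n_*\ord_E$ is centered on this curve for large $n$. Hence, for large $n$,
\begin{equation*}
z_n\in Z\quad\text{and}\quad z_{n+j}=g_j(z_n)
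\end{equation*}
for $N\le j<2N$. Every $j\ge N$ is a sum of integers in this range, so the same holds for all $j\ge N$.

We claim that $z_n\notin I'$ for large $n$. Otherwise some $z\in I'$ occurs infinitely often, and $g_l(z)=z$ for some $l\ge N$. Then $z$ has a finite orbit. As $z\notin\Sigma$, it follows that $z\notin I$. So $g_j(z)\in\Sigma$ for some $j$ with $N\le j<2N$. But then $z=g_{3l}(z)=g_{3l-j}(g_j(z))\in\Sigma$, a contradiction.

Thus, for large $n$, the maps $F^j$ with $N\le j<2N$ are regular at $z_n$ and send it to $z_{n+j}$. By composition, so do all $F^j$ with $j\ge N$. This proves Theorem~\ref{t:stab}.\qed

\begin{proof}[Proof of Lemma~\ref{l:periodic}]
Fix $z\in\Sigma$. For $0\le t\le1$, let $\mu_t$ be the monomial valuation with weights $(t,1,\dots,1)$ on $(w,y)$. The new prime over $z$ defines the valuation $M\mu_{1/M}$, whereas $\mu_0$ is the order of vanishing along $Z$.

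Let $E$ be a prime of $X$ containing $Z$. Then $\mu_0\ge\ord_E$ on $O(X)$. Applying this to the pullback by $F^n$ of a local equation of $L$, we get $G(\mu_0)\ge G(\ord_E)>0$. Now blow up $Z$ in $Y'$, and then the fiber over $z$ of the exceptional divisor. The $\mu_t$ are monomial with respect to the two exceptional divisors. By (D3), their normalizations lie in the dual complex of a single admissible compactification. So $t\mapsto G(\mu_t)$ is continuous, and $X_M$ is tight for large $M$.

Next fix $j$ with $N\le j<2N$. Let $(\tilde w,\tilde y)$ be the chosen parameters at $\tilde z=g_j(z)\in\Sigma$, and let $e\le\deg g_j$ be the local degree of $g_j$ at $z$. Choose generators $f$ of the coordinate ring of an affine neighborhood of $\tilde z$ in $X$, including $\tilde w$ and the $\tilde y_i$. The functions $f\circ F^j$ lie in $O(X)$. They thus have a common denominator $b\in\cO_{X,z}$ that does not vanish identically on $Z$. Let $\beta$ be the order of $b|_Z$ at $z$, and take $M>\beta+e$.

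Suppose $u\in\cO_{X,z}$ and $u|_Z$ has order at least $\gamma$ at $z$, where $\gamma<M$. Substituting $y=w^My'$ shows that $u/w^\gamma$ is regular at $z'$. It is a unit there if the order is exactly $\gamma$. Apply this to $b$ and to the functions $b\cdot(f\circ F^j)$. We find that $b/w^\beta$ is a unit at $z'$, that every $f\circ F^j$ is regular at $z'$ with value $f(\tilde z)$, and that $(\tilde w\circ F^j)/w^e$ is a unit at $z'$.

By~\eqref{e:order}, $b\cdot(\tilde y_i\circ F^j)$ belongs to $\cO_{X,z}\cap\fm^{e+1}=(y)^{e+1}$. Consequently
\begin{equation*}
(\tilde y_i/\tilde w^M)\circ F^j\in w^{(e+1)M-\beta-eM}(y')=w^{M-\beta}(y').
\end{equation*}
These functions are regular and vanish at $z'$. So $F^j:X_M\dashrightarrow X_M$ is regular at $z'$. There are finitely many pairs $(z,j)$, so one $M$ works for all of them.
\end{proof}

\section{Proofs of Theorems A and B}\label{s:AB}

We first check that Theorem~\ref{t:stab} applies. Under the hypotheses of Theorem~A we have $\la_2<\la_1^2$. For $d=3$ this is assumed, since $\la_2\le\la_1^2$ always holds. For $d\ge4$, log-concavity gives $\la_2\le\la_2\la_4\le\la_3^2<\la_1^2$. Proposition~\ref{p:dim} now shows that $k\le1$, and that $k=0$ if $\la_2<\la_1$.

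Under the hypotheses of Theorem~B, the numbers $1,\la_1,\dots,\la_1^{d-2}$ are linearly independent over $\Q$. They belong to the value group of $\nu_*$. By Abhyankar's inequality, the rational rank of this group is at most $d-k$. So again $k\le1$.

Let $X$ and $n_0$ be given by Theorem~\ref{t:stab}. Since $X$ is $\Q$-factorial, $\Pic(X)\otimes\Q$ is the space of $\Q$-divisors at infinity. As $F$ maps $\C^d$ into itself, such a divisor $D$ has pullback
\begin{equation*}
F^{n*}D=\sum_E(F^n_*\ord_E)(D)\,E,
\end{equation*}
where $E$ runs over the primes. If $F^j$ is regular at the center of a valuation $\mu$, then $\mu(F^{j*}D)=(F^j_*\mu)(D)$. For $n,j\ge n_0$ we may take $\mu=F^n_*\ord_E$. This shows that $F^{n*}F^{j*}D$ and $F^{(n+j)*}D$ have the same coefficient along every prime $E$, and proves both theorems.\qed

\smallskip
For the Corollary, recall that an automorphism of $\C^d$ satisfies $\la_d=1$ and $\la_p(F^{-1})=\la_{d-p}(F)$. In dimension three, Theorem~A therefore applies to $F$ unless $\la_1(F^{-1})=\la_1(F)^2$. In that case $\la_2(F^{-1})=\la_1(F)<\la_1(F^{-1})$, so it applies to $F^{-1}$. In dimension four, the hypothesis of the Corollary is exactly $\la_3<\la_1$.\qed

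\section{Examples with $\la_3$ close to $\la_1$}\label{s:C}

We prove Theorem~C. Let $d=2m+1$ and $\zeta=1+2i$. The number $\zeta/\bar\zeta$ is not an algebraic integer, so the argument of $\zeta$ is an irrational multiple of $\pi$. Identify $\Z^{2m}$ with $\Z[i]^m$ and define
\begin{equation*}
B(v_1,\dots,v_m)=(\zeta v_m,v_1,\dots,v_{m-1}).
\end{equation*}
Then $B^m$ is multiplication by $\zeta$, so all eigenvalues of $B$ have modulus $5^{1/(2m)}$.

Let $\iota:\Z^{2m}\to\Z^d$ be the inclusion of the first $2m$ coordinates, and define $p:\Z^d\to\Z^{2m}$ by $p(u)_l=u_l-2u_d$. The kernel of $p$ is spanned by $w=(2,\dots,2,1)$. For a large integer $a$, the linear map
\begin{equation*}
Au=\iota Bp(u)+a(u_1+\dots+u_d)w
\end{equation*}
has positive entries. It satisfies $pA=Bp$ and $Aw=\la w$, where $\la=a(4m+1)$.

Let $F$ be the monomial map whose components have the rows of $A$ as exponents. It is a dominant polynomial mapping. By~\cite{FW,Li}, its $l$-th dynamical degree is the product of the $l$ largest moduli of eigenvalues of $A$. Hence
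\begin{equation*}
\la_1=\la,\qquad\la_2=5^{1/(2m)}\la<\la^2,\qquad\la_3=5^{1/m}\la.
\end{equation*}

The degree of $F^n$ is the largest coordinate of $u^{(n)}=A^n(1,\dots,1)$. Since $\la^{-n}u^{(n)}$ tends to a positive multiple of $w$, this is one of the first $2m$ coordinates for large $n$. Each complex component of $p(u^{(mj)})$ equals $-(1+i)\zeta^j$. Taking the larger of its real and imaginary parts, we get for large $j$
\begin{equation}\label{e:deg}
\deg F^{mj}=2u^{(mj)}_d-\operatorname{Re}\zeta^j+|\operatorname{Im}\zeta^j|.
\end{equation}

Suppose that $F^N$ is algebraically stable on a $\Q$-factorial compactification. The degree of $F^n$ is the coefficient in $F^{n*}L$ of the strict transform of the hyperplane at infinity. So $j\mapsto\deg F^{Nmj}$ satisfies a linear recurrence. By~\eqref{e:deg}, the sequence $|\operatorname{Im}\zeta^{Nj}|+\operatorname{Im}\zeta^{Nj}$ satisfies one too, for large $j$. Its zero set is $\{j\ |\ \operatorname{Im}\zeta^{Nj}\le0\}$. Since irrational rotations have dense orbits, this set is infinite and contains no infinite arithmetic progression. But by the Skolem--Mahler--Lech theorem, the zero set of a linear recurrence sequence is a finite union of points and arithmetic progressions. This contradiction proves Theorem~C.\qed

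\end{document}
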